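\documentclass[11pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{latexsym}
\usepackage{amsmath}

\def\01{\{0,1\}}
\newcommand{\so}{{\rm bs0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{{\cal M}}
\newcommand{\rank}{\mathit{rank}}
\newcommand{\mon}{\mathit{mon}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newenvironment{proof}
{\noindent {\bf Proof }}
{{\hfill $\Box$}\par\medskip}

\begin{document}

\title{Communication Complexity Upper Bounds by Polynomials:\\
The Log-Rank Conjecture for AND-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buhrman and de Wolf showed that the logarithm of the rank is a lower bound
on exact quantum communication, even with unlimited prior entanglement, and
that this bound is polynomially tight for $f(x,y)=g(x\wedge y)$ when $g$ is
symmetric or monotone. We show that it is polynomially tight for {\em every}
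Boolean $g$: if $f$ has rank $r$, then it has a classical deterministic
protocol with $O(\log^4 r)$ bits. This proves the log-rank conjecture for
AND-functions, and the polynomial equivalence of their classical and exact
quantum communication complexity. The previous bound, $O(\log^5 r\cdot\log n)$,
due to Knop, Lovett, McGuire and Yuan, depends on the input length $n$, whose
logarithm can be polynomial in $r$. We also show that every Boolean function
with $r$ monomials has an AND-decision tree of depth $O(\log^7 r)$, again
independently of $n$.
\end{abstract}

\section{Introduction and Statement of Results}

In the communication model of Yao~\cite{yao}, Alice holds an input $x$, Bob
holds an input $y$, and they have to find a Boolean value $f(x,y)$ while
exchanging as few bits as they can. The number of bits that a deterministic
protocol needs is written $D(f)$. It is at least $\log\rank(f)$, where
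$\rank(f)$ is the real rank of the matrix of values of $f$~\cite{ms}.
The {\em log-rank conjecture} of Lov\'asz and Saks~\cite{ls} says that $D(f)$
is also at most a polynomial in $\log\rank(f)$. For general $f$ the best upper
bound is $O(\sqrt{\rank(f)})$, due to Sudakov and Tomon~\cite{st} following
Lovett~\cite{lovett}, and the largest known gap is
quadratic~\cite{gpw,pabbaraju}.

In the quantum version of the model the players send qubits and may share
EPR-pairs in advance. Let $Q^*(f)$ be the cost of computing $f$ without error
in this way. Buhrman and de Wolf~\cite{bw} proved
\begin{equation}\label{eqlower}
Q^*(f)\geq\frac{\log\rank(f)}{2}.
\end{equation}
The constant is optimal. The question that remains is how far above this bound
the classical complexity can lie, since that limits what exact quantum
protocols can gain.

The purpose of this paper is to answer that question, up to a polynomial, for
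all {\em AND-functions} $f(x,y)=g(x\wedge y)$, where $g:\01^n\rightarrow\01$
is arbitrary. Disjointness and inner product are of this form. For such $f$
the rank equals the number $\mon(g)$ of monomials of the real multilinear
polynomial of $g$~\cite{bw}. We write $r$ for this number, and assume
$r,n\geq 2$ in asymptotic statements.

\subsection{Upper bounds for protocols}

Buhrman and de Wolf showed that $D(f)$ and $Q^*(f)$ are linearly related for
symmetric $g$, and quadratically related for monotone $g$; the latter rests on
the work of Lov\'asz and Saks~\cite{ls}. The first open problem of their paper
asks whether a polynomial relation holds at least for all AND-functions.
Lin and Zhang~\cite{lz} treated functions $g$ of small alternating number.
The closest earlier result is that of Knop, Lovett, McGuire and
Yuan~\cite{klmy}, who proved for all $g$ that
$$
D(f)\in O(\log^5 r\cdot\log n).
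$$
This gives the log-rank conjecture when $n$ is at most quasipolynomial in $r$,
and they left the remaining case open. In that case the bound can be very weak,
because $\log n$ can be polynomial in $r$ even when no two variables occur in
exactly the same monomials.%
\footnote{Take the addressing function with $k$ address bits. Introduce a
variable $w_K$ for each nonempty set $K$ of addresses, and replace the data bit
at address $a$ by $\prod_{K\ni a}w_K$. Then $r=3^k$ and $\log n\geq 2^k$.}
Our main result removes the dependence on $n$, and also lowers the exponent:
\begin{equation}\label{eqmain}
D(f)\in O(\log^4\rank(f))\quad\mbox{and hence}\quad D(f)\in O(Q^*(f)^4)
\end{equation}
for every AND-function $f$. Because $n$ plays no role, the same bounds hold for
every Boolean function of the meet of two elements of a finite lattice.

The factor $\log n$ in~\cite{klmy} is the price of naming a variable.
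Our players name only monomials, at a price of about $\log r$ bits each.
This is enough because of a simple fact about collisions. Take any list of many
more than $\log^2 r$ monomials of $g$. For most entries of the list, setting
the variables of the {\em other} entries to~1 either makes that entry constant
or makes it coincide with another monomial. A counting argument turns this fact
into a short message that disposes of a quarter of the monomials that still
matter.

The situation for bounded-error protocols is different. Bhattacharya, Byramji,
Chattopadhyay, Dahiya and Lovett~\cite{bbcdl} recently proved
$D(f)\in O(Q_2^*(f)^7\log^2 n)$ for AND-functions, where $Q_2^*$ is the
bounded-error version of $Q^*$. There some dependence on $n$ is necessary:
if $g(x)=1$ iff $|x|\geq n-1$, then $D(f)\geq\log n$, while a public-coin
protocol needs only $O(1)$ bits~\cite{bw}. For general total functions,
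Gavinsky~\cite{gavinsky} has separated bounded-error quantum and randomized
communication exponentially.

\subsection{Upper bounds for AND-decision trees}

An {\em AND-decision tree} may ask, in one query, for the AND of any set of
input bits. Let $D_\wedge(g)$ be the least depth of such a tree for $g$.
Alice and Bob can answer a query about $x\wedge y$ with two bits, so
$D(f)\leq 2D_\wedge(g)$. The bound of~\cite{klmy} is in fact a bound on
$D_\wedge(g)$, and the same paper proves the lifting theorem
$D_\wedge(g)\in O(D(f)^3\log n)$.

The protocol behind~(\ref{eqmain}) is not a decision tree. By a second argument
we remove the factor $\log n$ here too, at the cost of a larger exponent.
Both arguments use a sharper form of the combinatorial theorem of~\cite{klmy},
which says that the monomials of a Boolean function have a small hitting set.

\medskip

In summary, for $f(x,y)=g(x\wedge y)$ and $r=\rank(f)=\mon(g)$ we prove the
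following.
\begin{itemize}
\item $D(f)\in O(\log^4 r)$ and $Q^*(f)\leq D(f)\in O(Q^*(f)^4)$.
\item $D_\wedge(g)\in O(\log^3 r\cdot\min\{\log n,\log^4 r\})$.
The previous bound was $O(\log^5 r\cdot\log n)$.
\item The nonconstant monomials of $g$ have a hitting set of size
$O(\log^3 r)$. The previous bound was $O(\log^5 r)$.
\end{itemize}
We do not settle the log-rank conjecture for arbitrary $f$.

\section{Preliminaries}

Logarithms are to base 2. We identify $x\in\01^n$ with the subset of
$[n]=\{1,\ldots,n\}$ on which it is~1, so $x\wedge y$ is $x\cap y$.
A function $h:\01^n\rightarrow\01$ has unique real coefficients $a_S$ such that
$$
h(x)=\sum_{S\subseteq[n]}a_S\prod_{v\in S}x_v=\sum_{S\subseteq x}a_S .
$$
We call the set $S$ a {\em monomial} of $h$ if $a_S\neq 0$. The number of
monomials is $\mon(h)$, the largest size of a monomial is $\deg(h)$, and
$\M(h)$ is the family of {\em nonempty} monomials. A {\em hitting set} for a
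family of sets is a set that meets each of its members.

For $U\subseteq[n]$ let $h_U(x)=h(x\cup U)$. The coefficient of $T$ in $h_U$
is the sum of the $a_S$ with $S\setminus U=T$. The following facts are
immediate.
\begin{itemize}
\item[(F1)] Each monomial of $h_U$ is $S\setminus U$ for some monomial $S$
of $h$. In particular $\mon(h_U)\leq\mon(h)$. If exactly one monomial $S$ of
$h$ has $S\setminus U=T$, then $T$ is a monomial of $h_U$.
\item[(F2)] For fixed $y$, the monomials of $x\mapsto h(x\cap y)$ are the
monomials of $h$ that lie inside $y$.
\item[(F3)] If $B$ is an inclusion-minimal member of $\M(h)$, then
$h(B)\neq h(\emptyset)$. Conversely, every set $B$ with
$h(B)\neq h(\emptyset)$ contains a member of $\M(h)$.
\end{itemize}

The {\em 0-block sensitivity} $\so(h)$, introduced in~\cite{bw} and called
monotone block sensitivity in~\cite{klmy}, is the largest $b$ for which there
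are pairwise disjoint sets $Z,B_1,\ldots,B_b$ with $h(Z\cup B_i)\neq h(Z)$ for
all $i$. By (F3),
\begin{equation}\label{eqbs}
\so(h)=\max_{Z\subseteq[n]}\
\mbox{(largest number of pairwise disjoint members of $\M(h_Z)$)}.
\end{equation}
Fixing variables to 0 or to 1 does not increase $\so(h)$.

At the end of a protocol both players must know the output. Besides $D(f)$
and $Q^*(f)$ we use $Q(f)$ for exact protocols with qubits and no prior
entanglement, and $C^*(f)$ for exact protocols with classical bits and prior
EPR-pairs. We have $Q^*(f)\leq Q(f)\leq D(f)$ and
$Q^*(f)\leq C^*(f)\leq D(f)$. Our main results rely on just two published
theorems.

\begin{theorem}[Buhrman and de Wolf~\cite{bw}]\label{thbw}
Every total Boolean $f$ has $Q^*(f)\geq(\log\rank(f))/2$.
If $f(x,y)=g(x\wedge y)$, then $\rank(f)=\mon(g)$.
\end{theorem}

\begin{theorem}[Nisan and Szegedy~\cite{ns}]\label{thns}
If $H:\01^d\rightarrow\01$ satisfies $H(\{j\})\neq H(\emptyset)$ for all
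$j\in[d]$, then $d\leq 2\deg(H)^2$.
\end{theorem}

\section{Log-Rank Upper Bound}

\subsection{Overlaps and collisions of monomials}

The monomials of a sparse Boolean function have to overlap heavily.
Throughout the paper we write
$$
\phi(r)=8\log^2 r+4 .
$$
The next theorem is proved in Appendix~\ref{apppopular}.%
\footnote{In the language of~\cite{klmy}, it bounds the fractional monotone
block sensitivity by $O(\log^2 r)$. The bound in~\cite{klmy} is $O(\log^4 r)$;
see~\cite{bjkm} for further relations between these measures. The integral
version, $\so(h)\in O(\log^2 r)$, is already in~\cite{bw}, and it is all that
(\ref{eqmain}) needs. The fractional version is used in Section~\ref{secadt}.}

\begin{theorem}\label{thpopular}
Let $h$ be a Boolean function with $\mon(h)\leq r$, and let $R$ be a random
member of $\M(h)$, with any distribution. Then some $v\in[n]$ has
$\Pr[v\in R]>1/\phi(r)$.
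\end{theorem}

\begin{corollary}\label{corhit}
If $h$ is Boolean, $r\geq 1$ and $\mon(h)\leq r$, then $\so(h)<\phi(r)$, and
$\M(h)$ has a hitting set of size at most $1+\phi(r)\ln r$.
\end{corollary}

\begin{proof}
If $\M(h_Z)$ has $b\geq 1$ pairwise disjoint members, then
Theorem~\ref{thpopular} for the uniform distribution on them gives
$1/b>1/\phi(r)$. Now use~(\ref{eqbs}). For the hitting set, repeatedly apply
the theorem to the uniform distribution on the members of $\M(h)$ not yet hit,
and take the variable it provides. After $k$ steps at most $re^{-k/\phi(r)}$
members remain.
\end{proof}

We now come to the collisions. Let $(S_1,\ldots,S_d)$ be a sequence of members
of $\M(h)$, with repetitions allowed, and put $W_i=\bigcup_{j\neq i}S_j$.
Call position $i$ {\em isolated for $h$} if $S_i\setminus W_i$ is nonempty and
no monomial $S\neq S_i$ of $h$ has $S\setminus W_i=S_i\setminus W_i$.

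\begin{lemma}\label{lemisolated}
At most $\so(h)$ positions of any such sequence are isolated for $h$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of variables that occur in at least two positions, and let
$P_i=S_i\setminus W_i$. The $P_i$ are pairwise disjoint, and for each $i$ we
have $Z\subseteq W_i$ and $S_i\setminus Z=P_i$. Suppose $i$ is isolated.
A monomial $S$ of $h$ with $S\setminus Z=P_i$ also has $S\setminus W_i=P_i$,
so it must be $S_i$. By (F1), $P_i\in\M(h_Z)$. Thus the isolated positions
give pairwise disjoint members of $\M(h_Z)$, and~(\ref{eqbs}) applies.
\end{proof}

\subsection{The protocol}

It is convenient to solve a more general problem. Alice has a point $x$ from a
known set $X\subseteq\01^n$, Bob has a function $h$ from a known set $Y$ of
Boolean functions on $\01^n$, and they want $h(x)$. The {\em live} monomials
are
$$
L(X,Y)=\{S\mid S\in\M(h)\mbox{ for some }h\in Y,\mbox{ and }
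S\subseteq x\mbox{ for some }x\in X\}.
$$
If there are none, then $h(x)=h(\emptyset)$ and Bob knows the answer.
If Alice reveals that $W\subseteq x$, then Bob may replace $h$ by $h_W$.
We write $Y_W=\{h_W\mid h\in Y\}$. The next lemma says that one of the players
can always shrink the set of live monomials with a short message.%
\footnote{The scheme in which one player or the other shrinks the problem by a
constant factor goes back to Lov\'asz and Saks~\cite{ls} and to Yannakakis's
protocol for clique versus independent set~\cite{yannakakis}. Labelling classes
by short tuples resembles the use of fingerprints in the container
method~\cite{bms,saxton}, and Step~3 is a leave-one-out count of the kind used
in~\cite{gw}. Making monomials disjoint by setting variables to~1, as in
Lemma~\ref{lemisolated}, also occurs in~\cite{klmy}.}

\begin{lemma}\label{lemround}
Let $b\geq 1$ be an integer with $\so(h)\leq b$ for all $h\in Y$, and let
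$m=|L(X,Y)|\geq 1$. Then at least one of the following holds.
\begin{itemize}
\item[{\rm (A)}] $X$ can be partitioned into at most $(m+1)^{4b-1}$ classes,
such that for each class $X'$ there is a set $W$, contained in every $x\in X'$,
with $|L(X',Y_W)|\leq 3m/4$.
\item[{\rm (B)}] $Y$ can be partitioned into at most $(m+1)^{4b-1}$ classes,
such that each class $Y'$ has $|L(X,Y')|\leq 3m/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $L=L(X,Y)$ and $d=4b$. A {\em tuple} is a sequence $\tau$ of members of
$L$, with repetitions allowed, and $W_\tau$ is the union of its entries.
A tuple is {\em short} if its length is less than $d$; this includes the empty
tuple. There are at most $(m+1)^{d-1}$ short tuples. For $X^*\subseteq X$ and
$Y^*\subseteq Y$ define
\begin{align*}
X^*[\tau]&=\{x\in X^*\mid W_\tau\subseteq x\},\\
Y^*[\tau]&=\{h\in Y^*\mid\mbox{every entry of $\tau$ is in }\M(h)\},\\
A(X^*,\tau)&=\{S\setminus W_\tau\mid S\in L,\ S\not\subseteq W_\tau,\
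S\subseteq x\mbox{ for some }x\in X^*[\tau]\},\\
B(Y^*,\tau)&=\{S\in L\mid S\in\M(h)\mbox{ for some }h\in Y^*[\tau]\}.
\end{align*}
We claim that
\begin{equation}\label{eqcontain}
L(X^*[\tau],Y_{W_\tau})\subseteq A(X^*,\tau)\qquad\mbox{and}\qquad
L(X,Y^*[\tau])\subseteq B(Y^*,\tau).
\end{equation}
The second inclusion holds by definition. For the first, let
$T\in\M(h_{W_\tau})$ with $h\in Y$, and let $T\subseteq x$ with
$x\in X^*[\tau]$. By (F1), $T=S\setminus W_\tau$ for some $S\in\M(h)$.
Then $S\subseteq T\cup W_\tau\subseteq x$, so $S\in L$ and
$T\in A(X^*,\tau)$.

\medskip

{\bf Step 1: forming the classes.}
Start with $X^*=X$. As long as some short $\tau$ has $X^*[\tau]\neq\emptyset$
and $|A(X^*,\tau)|\leq 3m/4$, make $X^*[\tau]$ a class, with $W=W_\tau$, and
remove it from $X^*$. From then on $X^*[\tau]$ is empty, so no tuple is used
twice. If $X^*$ becomes empty, then (A) holds by~(\ref{eqcontain}).

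Separately, start with $Y^*=Y$. As long as some short $\tau$ has
$Y^*[\tau]\neq\emptyset$ and $|B(Y^*,\tau)|\leq 3m/4$, make $Y^*[\tau]$ a class
and remove it from $Y^*$. If $Y^*$ becomes empty, then (B) holds.

Suppose that both processes stop with nonempty remainders $X^*$ and $Y^*$.
We derive a contradiction. Call $\tau$ {\em feasible} if $X^*[\tau]$ and
$Y^*[\tau]$ are both nonempty. The empty tuple is feasible, feasibility does
not depend on the order of the entries, and it is preserved by deleting an
entry. Since the processes have stopped, every short feasible $\tau$ satisfies
\begin{equation}\label{eqlarge}
|A(X^*,\tau)|>3m/4\qquad\mbox{and}\qquad|B(Y^*,\tau)|>3m/4 .
\end{equation}

{\bf Step 2: extending a feasible tuple.}
Call position $i$ of a tuple $(S_1,\ldots,S_j)$ {\em good} if, with $W_i$ the
union of the other entries, $S_i\setminus W_i$ is nonempty and no $S\in L$
other than $S_i$ has $S\setminus W_i=S_i\setminus W_i$. We claim that for each
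short feasible $\tau$, more than $m/4$ sets $S\in L$ make $(\tau,S)$ a feasible
tuple whose last position is good.

Consider the map $S\mapsto S\setminus W_\tau$ on $L$. Every member of
$A=A(X^*,\tau)$ has a preimage. If $u$ of them have exactly one preimage, then
$u+2(|A|-u)\leq m$, so $u>m/2$ by~(\ref{eqlarge}). Let $S$ be one of these $u$
unique preimages. The last position of $(\tau,S)$ is good. By the definition
of $A$, the set $S$ lies inside some $x\in X^*[\tau]$, so $X^*[(\tau,S)]$ is
nonempty. Fewer than $m/4$ members of $L$ are outside $B(Y^*,\tau)$, so more
than $m/4$ of the unique preimages also have $Y^*[(\tau,S)]$ nonempty.
This proves the claim.

\medskip

{\bf Step 3: counting good positions.}
Let $N_j$ be the number of feasible tuples of length $j$. By Step~2 and
induction, $N_j>0$ for all $j\leq d$. Also $N_d\leq mN_{d-1}$. By Step~2 again,
more than $N_{d-1}m/4\geq N_d/4$ feasible tuples of length $d$ have a good last
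position. By symmetry the same is true for each of the $d$ positions.
Hence some feasible $\tau=(S_1,\ldots,S_d)$ has more than $d/4=b$ good
positions.

Choose $x\in X^*[\tau]$ and $h\in Y^*[\tau]$. All entries of $\tau$ are in
$\M(h)$. Let $i$ be a good position, and let $S$ be a monomial of $h$ with
$S\setminus W_i=S_i\setminus W_i$. Then $S$ is nonempty and
$S\subseteq W_\tau\subseteq x$, so $S\in L$. As $i$ is good, $S=S_i$.
Thus every good position is isolated for $h$. This gives more than
$b\geq\so(h)$ isolated positions, contrary to Lemma~\ref{lemisolated}.
\end{proof}

\begin{theorem}\label{theval}
Let $b,r\geq 1$ be integers. Let $Y$ be a set of Boolean functions on $\01^n$,
each with $\so(h)\leq b$, such that $|\bigcup_{h\in Y}\M(h)|\leq r$.
If Alice has $x\in\01^n$ and Bob has $h\in Y$, then they can compute $h(x)$
deterministically with at most $10\,b\log^2(2r)+1$ bits.
\end{theorem}

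\begin{proof}
The players maintain a pair $(X,Y)$, known to both, such that Alice's point is
in $X$ and Bob's current function is in $Y$. At the start $X=\01^n$ and
$|L(X,Y)|\leq r$. While $L(X,Y)$ is nonempty they apply Lemma~\ref{lemround},
with a choice of case and partition that is fixed in advance for each pair.
In case (A), Alice names her class $X'$, the pair becomes $(X',Y_W)$, and Bob
replaces $h$ by $h_W$. This does not change $h(x)$, because $W\subseteq x$,
and it does not increase the 0-block sensitivity. In case (B), Bob names his
class $Y'$ and the pair becomes $(X,Y')$. When no live monomial is left, Bob
sends $h(\emptyset)$, which equals $h(x)$.

Each round multiplies the number of live monomials by at most $3/4$, so there
are at most $1+\log_{4/3}r\leq\frac52\log(2r)$ rounds. Each round costs at most
$\lceil(4b-1)\log(r+1)\rceil\leq 4b\log(2r)$ bits.
\end{proof}

This gives our main result.

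\begin{theorem}\label{thmain}
Let $g:\01^n\rightarrow\01$ be nonconstant, $f(x,y)=g(x\wedge y)$, and
$r=\rank(f)$. Then
$$
D(f)\leq 10\,\so(g)\log^2(2r)+1\leq 80\log^4(2r)+1 .
$$
\end{theorem}

\begin{proof}
By Theorem~\ref{thbw}, $\mon(g)=r$. Bob's input $y$ determines the function
$x\mapsto g(x\cap y)$. Its monomials are among those of $g$ by (F2), and its
0-block sensitivity is at most $\so(g)$. Theorem~\ref{theval} gives the first
inequality. The second follows from Corollary~\ref{corhit}, since
$\phi(r)\leq 8\log^2(2r)$.
\end{proof}

\subsection{Some consequences}

Theorem~\ref{thbw} gives $\log(2r)\leq 2Q^*(f)+1$. We therefore obtain the
equivalence that Buhrman and de Wolf asked for:

\begin{corollary}\label{corquantum}
If $g$ is any Boolean function and $f(x,y)=g(x\wedge y)$, then
$$
Q^*(f)\leq D(f)\leq 80\,(2Q^*(f)+1)^4+1 .
$$
Hence $D(f)$, $Q(f)$, $C^*(f)$, $Q^*(f)$ and $\log\rank(f)$ are all
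polynomially related.
\end{corollary}

Lov\'asz and Saks~\cite{ls} studied problems about the meet of two lattice
elements, and proved the log-rank conjecture for the monotone ones.
Monotonicity can now be dropped.

\begin{corollary}\label{corlattice}
Let $\Lambda$ be a finite lattice, let $\gamma:\Lambda\rightarrow\01$ be
arbitrary, and let $f(a,a')=\gamma(a\wedge a')$. Then
$D(f)\in O(\log^4\rank(f))$.
\end{corollary}

\begin{proof}
For $x\subseteq\Lambda$ let $\pi(x)$ be the meet of the elements {\em not} in
$x$, where the empty meet is the top element. Then $\pi$ is onto $\Lambda$ and
$\pi(x\cap y)=\pi(x)\wedge\pi(y)$. So the matrix of the AND-function of
$\gamma\circ\pi$ is the matrix of $f$ with rows and columns repeated.
Repetition changes neither $D$ nor the rank, and Theorem~\ref{thmain} applies.
\end{proof}

Theorem~\ref{theval} does not need any structure on Bob's side, so it also
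covers problems that are not AND-functions.

\begin{corollary}
Let $f:\01^n\times Y\rightarrow\01$ have rank $k\geq 2$, and suppose that each
of the functions $x\mapsto f(x,y)$ has at most $s\geq 2$ monomials. Then
$D(f)\in O(\log^2 s\cdot\log^2(sk))$.
\end{corollary}

\begin{proof}
Some $k$ of these functions span the rest, so at most $sk$ monomials occur
altogether. Each function has 0-block sensitivity less than $\phi(s)$ by
Corollary~\ref{corhit}. Apply Theorem~\ref{theval}.
\end{proof}

\section{AND-Decision Trees}\label{secadt}

The tree of~\cite{klmy} lists variables that occur in many monomials, and finds
the first zero in the list by binary search, a device taken from Loff and
Mukhopadhyay~\cite{lm}. Such a list may have $n$ entries. We keep the binary
search, but we list {\em sets} of variables, and we show that a list of length
quasipolynomial in $r$ is enough. For an integer $r\geq 1$ put
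$$
k=\lceil\phi(r)\rceil,\qquad t=\lfloor 2\log r\rfloor+1,\qquad d=kt,\qquad
\eps=\frac{1}{12k}.
$$

\begin{lemma}\label{lemlist}
Let $h$ be Boolean with $\mon(h)\leq r$, and let $L\subseteq\M(h)$ have size
$m\geq 1$. There are pairwise disjoint nonempty sets
$T_1,\ldots,T_N\subseteq[n]$, with $N\leq(r+1)^{d+1}$ and with union $U$,
such that
\begin{enumerate}
\item each $T_i$ is contained in at least $\eps m$ members of $L$, and
\item at most $m/2$ members of $\M(h_U)$ have the form $S\setminus U$ with
$S\in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em difference of $h$} is a set $S_0\setminus(S_1\cup\cdots\cup S_j)$ with
$0\leq j\leq d$ and all $S_i\in\M(h)$. There are at most $(r+1)^{d+1}$
differences. Start with an empty list and $U=\emptyset$. As long as there is a
difference $P$ such that $P\setminus U$ is nonempty and contained in at least
$\eps m$ members of $L$, append $P\setminus U$ to the list and add its elements
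to $U$. No difference is used twice, so the list has the required length, and
it satisfies item~1.

For the final $U$, let $h'=h_U$ and let $L'$ be the family counted in item~2.
Suppose that $|L'|>m/2$. By (F1), each difference $P'$ of $h'$ equals
$P\setminus U$ for a difference $P$ of $h$. So if $P'$ is nonempty, it is
contained in fewer than $\eps m$ members of $L$. Distinct members of $L'$ come
from distinct members of $L$ that contain them. Therefore, for $R$ uniform
in $L'$,
\begin{equation}\label{eqspread}
\Pr[P'\subseteq R]\leq 2\eps\qquad
\mbox{for every nonempty difference $P'$ of $h'$.}
\end{equation}

Draw $R_1,\ldots,R_d$ independently and uniformly from $L'$, and let $V$ be the
set of variables that occur in at least $t$ of them. We show that, with
positive probability, setting the variables of $V$ to~1 causes no collision
at all.

Fix a nonempty set $P_0=S\setminus S'$ with $S\in\M(h')$ and
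$S'\in\M(h')\cup\{\emptyset\}$. There are at most $r^2$ such sets.
For $j=1,\ldots,d$, say that step $j$ {\em stalls} if $P_{j-1}\subseteq R_j$.
Put $P_j=P_{j-1}$ if it stalls, and $P_j=P_{j-1}\setminus R_j$ otherwise.
All $P_j$ are nonempty. For $j\leq d$, the set $P_{j-1}$ is a difference of
$h'$ and is determined by $R_1,\ldots,R_{j-1}$. By~(\ref{eqspread}), each step
stalls with conditional probability at most $2\eps$, whatever happened before.
An element of $P_d$ belongs to $R_j$ only if step $j$ stalls. Hence
$P_0\subseteq V$ requires at least $t$ stalls, and
$$
\Pr[P_0\subseteq V]\leq\binom{d}{t}(2\eps)^t
\leq\left(\frac{2e\eps d}{t}\right)^t=\left(\frac{e}{6}\right)^t
<2^{-t}<\frac{1}{r^2}.
$$
We may therefore fix $R_1,\ldots,R_d$ so that no such $P_0$ lies inside $V$.

Now $S\mapsto S\setminus V$ is injective on $\M(h')\cup\{\emptyset\}$.
By (F1), each $R_j\setminus V$ is in $\M(h'_V)$. Every variable occurs in fewer
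than $t$ of these $d$ sets. So for uniform $j\in[d]$, every variable lies in
$R_j\setminus V$ with probability less than $t/d=1/k\leq 1/\phi(r)$.
Since $h'_V$ is Boolean and has at most $r$ monomials, this contradicts
Theorem~\ref{thpopular}.
\end{proof}

\begin{theorem}\label{thadt}
If $g:\01^n\rightarrow\01$ has $r\geq 2$ monomials, then
$D_\wedge(g)\in O(\log^3 r\cdot\min\{\log n,\log^4 r\})$.
\end{theorem}

\begin{proof}
The tree works in stages. Let $X$ be the set of inputs consistent with the
answers so far. We maintain a function $h$, obtained from $g$ by setting some
variables to~1, that agrees with $g$ on $X$. Initially $h=g$. Let
$L=L(X,\{h\})$ and $m=|L|$. If $m=0$, output $h(\emptyset)$.

Otherwise take $T_1,\ldots,T_N$ from Lemma~\ref{lemlist}. By binary search,
find the largest $i\in\{0,\ldots,N\}$ such that the input $x$ contains
$T_1\cup\cdots\cup T_i$. This takes at most $\lceil\log(N+1)\rceil$
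AND-queries. There are two cases.

{\bf Case 1: $\bf i<N$.}
No input consistent with the answers contains $T_{i+1}$. Keep $h$ as it is.
The at least $\eps m$ members of $L$ that contain $T_{i+1}$ are no longer live.

{\bf Case 2: $\bf i=N$.}
Every consistent input contains $U$. Replace $h$ by $h_U$. A live monomial $T$
of $h_U$ equals $S\setminus U$ for some $S\in\M(h)$, and a consistent input
that contains $T$ also contains $S$. Hence $S\in L$, and by
Lemma~\ref{lemlist} at most $m/2$ monomials are now live.

In both cases $m$ is multiplied by at most $1-\eps$. So there are at most
$1+(\ln r)/\eps\in O(\log^3 r)$ stages. The $T_i$ are disjoint and nonempty,
so $N\leq n$. Also $N\leq(r+1)^{d+1}$ with $d\in O(\log^3 r)$. Each stage thus
makes $O(\min\{\log n,\log^4 r\})$ queries.
\end{proof}

Together with Theorem~\ref{thbw}, this gives a lifting theorem that does not
depend on $n$ and that holds even for exact quantum protocols.

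\begin{corollary}
If $f(x,y)=g(x\wedge y)$ and $\mon(g)\geq 2$, then $D(f)\leq 2D_\wedge(g)$ and
$D_\wedge(g)\in O(Q^*(f)^7)$. Moreover,
$D(f)\in O(\log^3\rank(f)\cdot\min\{\log n,\log\rank(f)\})$.
\end{corollary}

\section{Open Problems}

We close with three questions. First, what is the best exponent $c$ for which
$D(f)\in O(\log^c\rank(f))$ holds for all AND-functions? We have shown that
$c=4$ works. For a lower bound, compose a Boolean function $H$ on $N$ variables
with addressing functions of size polynomial in $N$. The result has
$N^{O(\deg(H))}$ monomials, and its AND-function contains the composition of
$H$ with the indexing gadget. By the simulation theorem of G\"o\"os, Pitassi
and Watson~\cite{gpw}, the communication complexity is then at least of the
order of the decision tree depth of $H$. Their nearly quadratic gap between
depth and degree shows that $c\geq 2$. An exponent $c<3$ would improve the
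bound $O(\deg(H)^3)$ of Midrij\=anis~\cite{midrijanis} on the depth, whenever
$N$ is polynomial in the degree. So $c=3$ is the natural next target.
Theorem~\ref{thadt} reaches it, up to a factor $\log\log r$, when $n$ is
polylogarithmic in $r$.

Second, are the bounded-error quantum and the public-coin randomized
complexities of AND-functions polynomially related, with no dependence on $n$?
The example in the introduction shows that a proof cannot pass through $D(f)$
as the one in~\cite{bbcdl} does.

Third, are $D(f)$ and $Q^*(f)$ polynomially related for all total $f$?
This half of the question in~\cite{bw} remains open, as does the log-rank
conjecture, which would imply it. Lemma~\ref{lemisolated} evaluates $h$ at
points that are assembled from pieces of monomials, so it needs $h$ to be
defined on the whole cube. We know of no substitute for this in a general
matrix of low rank.

\appendix
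\section{Proof of Theorem~\ref{thpopular}}\label{apppopular}

The proof follows the plan of the sparsity lower bound in~\cite{bw}: reduce to
a function of low degree and high sensitivity, and apply the bound of Nisan and
Szegedy. Here the blocks may overlap, and we control the degree by a
path-counting argument in the style of the switching lemma~\cite{hastad}.
The corresponding bound for degree instead of sparsity is due to Kulkarni and
Tal~\cite{kt}.

\bigskip

\noindent
{\bf Theorem~\ref{thpopular}}\
{\it Let $h$ be a Boolean function with $\mon(h)\leq r$, and let $R$ be a
random member of $\M(h)$, with any distribution. Then some $v\in[n]$ has
$\Pr[v\in R]>1/\phi(r)$.}

\bigskip

\begin{proof}
Let $p=\max_v\Pr[v\in R]$ and $d=\lfloor 1/(4p)\rfloor$. It suffices to show
$d\leq 2\log^2 r$, because then $1/p<4(d+1)\leq\phi(r)$. We may assume
$d\geq 1$. Replace each value of $R$ by an inclusion-minimal member of $\M(h)$
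contained in it. We still have $\Pr[v\in R]\leq p$ for all $v$, and by (F3) we
now always have $h(R)\neq h(\emptyset)$.

Draw independent copies $R_1,\ldots,R_d$ of $R$. For $u\in\01^d$ define
$$
H(u)=h\Big(\bigcup_{j:u_j=1}R_j\Big)=\sum_S a_S\,C_S(u),
$$
where the sum is over the monomials of $h$, and $C_S(u)$ is 1 if
$S\subseteq\bigcup_{j:u_j=1}R_j$ and 0 otherwise. The function $H$ is Boolean,
and $H(\{j\})\neq H(\emptyset)$ for all $j$. By Theorem~\ref{thns} it is enough
to find an outcome of $R_1,\ldots,R_d$ for which every $C_S$ has degree at most
$\log r$.

For given $R_1,\ldots,R_d$, the following ordinary decision tree computes
$C_S(u)$. Let $K$ be the union of those $R_j$ for which $u_j$ has been queried
and found to be~1. If $S\subseteq K$, output~1. Otherwise let $v$ be the least
element of $S\setminus K$. If no unqueried index $j$ has $v\in R_j$, output~0.
If there is such an index, query $u_j$ for the least one, and repeat.

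Let $\ell=\lfloor\log r\rfloor+1$, and suppose that this tree has depth at
least $\ell$. Then there are distinct indices $j_1,\ldots,j_\ell$ and answers
$\alpha_1,\ldots,\alpha_{\ell-1}\in\01$ such that for every $i\leq\ell$ the set
$$
S\setminus\bigcup_{i'<i,\ \alpha_{i'}=1}R_{j_{i'}}
$$
is nonempty and its least element $v_i$ lies in $R_{j_i}$. Fix the indices and
the answers. Then $v_i$ is a function of $R_{j_1},\ldots,R_{j_{i-1}}$, and
$R_{j_i}$ is independent of these sets. So all $\ell$ conditions hold with
probability at most $p^\ell$. By a union bound over monomials, indices and
answers, the probability that some tree has depth at least $\ell$ is at most
$$
r\,d^{\ell}\,2^{\ell-1}p^\ell\leq r\,2^{\ell-1}4^{-\ell}=r\,2^{-\ell-1}<1 .
$$
Hence for some outcome all the trees have depth at most $\ell-1\leq\log r$.
The degree of a function is at most the depth of a decision tree that computes
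it, so this outcome is as required.
\end{proof}

\end{document}
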